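# An O(log OPT)-approximation for Minimum Bisection

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time $O(\log k)$-approximation for Minimum Bisection, where $k$ is the number of edges in an optimal bisection. The output is exactly balanced, and edge costs are arbitrary. The best previous ratios were Räcke's $O(\log n)$ and, as a function of $k$ alone, $O(k)$. The proof shows that all cuts of at most $k$ edges in an $m$-edge graph are captured, up to a factor $O(\log k+\log\log m)$, by polynomially many graphs of treewidth $O(\log m)$. We also obtain an $O(\log k)$-approximation for Small Set Expansion that respects the size bound, and an $O(\log s)$-approximation for cutting off exactly $s$ vertices.

## 1. Introduction

Minimum Bisection asks for a cheapest partition of an $n$-vertex graph into two equal halves. Let $k$ be the number of edges cut by an optimal solution.

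### Previous results

Feige and Krauthgamer [FK] gave the first polylogarithmic approximation. The best known ratio is $O(\log n)$, due to Räcke [Rä].

Ratios of $O(\log k)$ or better are known when the size constraint may be violated by a constant factor. For balanced separators, there are ratios $O(\log k)$ [ENRS] and $O(\sqrt{\log k})$ [FHL]. Following Wahlström [Wa], Anand, Lee, Li and Saranurak [ALLS] asked for $\operatorname{polylog}(k)$-approximations for Sparsest Cut and Small Set Expansion. They obtained $O(\log k)$ for both, but their Small Set Expansion algorithm may exceed the size bound by a constant factor.

With an exact size constraint, ratios depending only on $k$ have come from parameterized algorithms. Unweighted Minimum Bisection was solved in time $2^{O(k^3)}n^{O(1)}$ in [CLPPS] and in time $2^{O(k\log k)}n^{O(1)}$ in [CKL+]. Kumabe [Ku] and Anand, Kipouridis and Węgrzycki [AKW] recently achieved $2^{O(k)}n^{O(1)}$. Using their algorithms for $k\le\log n$ and Räcke's otherwise gives ratio $O(k)$ in polynomial time. To my knowledge, no ratio $o(k)$ was known.

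### New results

Write $\delta(S)$ for the set of edges leaving $S$. Logarithms are to base 2.

**Theorem 1.** There is a deterministic polynomial-time algorithm for the following task. The input is a graph with positive rational edge costs $c$, positive integer vertex weights $a$ given in unary, and an integer $b$. Call a vertex set $S$ *feasible* if $a(S)=b$. If a feasible set exists, the algorithm returns a feasible $S'$ such that
$$c(\delta(S'))\le O\big(\log(2+|\delta(S)|)\big)\cdot c(\delta(S))\qquad\text{for every feasible }S .$$

Taking $a\equiv1$ and $b=\lfloor n/2\rfloor$ gives an $O(\log k)$-approximation for Minimum Bisection. Since $k\le n^2$, this matches Räcke's ratio up to a constant, and it is $o(\log n)$ whenever $k=n^{o(1)}$. For example, at $k=\log^2 n$ the ratio drops from $O(\log n)$ to $O(\log\log n)$. We do not improve the worst-case ratio in terms of $n$. Any ratio $o(\log k)$ would do so.

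**Corollary 2.** The following are achievable in polynomial time.

1. An $O(\log(2+k))$-approximation for Small Set Expansion, $\min_{1\le|S|\le s}|\delta(S)|/|S|$, that returns a set of size at most $s$. Here $k$ is the cut size of an optimal set.
2. An $O(\log(1+s))$-approximation for the cheapest cut with exactly (or at most) $s$ vertices on one side. One may require this side to contain one given terminal and avoid another.
3. A randomized $O(\log(2\,\mathrm{OPT}/\lambda)+\log\log n)$-approximation for Minimum Bisection in connected weighted graphs with global minimum cut $\lambda$.

Item 1 removes the size violation from [ALLS]. For item 2, the previous ratios were $O(\log n)$ [Rä, Z14], $O(1+s/\log n)$ for the exact-size version [FKN], and $s+1$ for the at-most version with terminals [Z16].

Theorem 1 follows from a structural result. A *labeling* $\zeta$ of a multigraph $G$ maps its vertices to an arbitrary set, and $\delta_G(\zeta)$ is the set of edges whose ends get different labels. A *host* for $G$ is a multigraph $H$ together with a map $\psi:V(G)\to V(H)$ such that
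$$|\delta_G(\xi\circ\psi)|\le|\delta_H(\xi)|\qquad\text{for every labeling }\xi\text{ of }H .$$

**Theorem 3.** Given a multigraph $G$ with $m$ edges and an integer $1\le k\le m$, one can compute in deterministic polynomial time a list of hosts, each with a tree decomposition of width $O(\log 2m)$, with the following property. For every labeling $\zeta$ with $|\delta_G(\zeta)|\le k$, some host $(H,\psi)$ in the list has a labeling $\xi$ with $\xi\circ\psi=\zeta$ and
$$|\delta_H(\xi)|\le O(\log 2k+\log\log 4m)\cdot|\delta_G(\zeta)| .$$

### Method and credit

Our contraction step is in the spirit of the rounding of Behbahani, Dalirrooyfard, Fata and Nevmyvaka [BDFN] for partitioning with at most $r$ moves. They merge vertices of a fractional solution at a resolution of about $1/(r+1)$, which depends on the budget and not on $n$. The merging exceeds the integer budget by less than one unit, and hence not at all.

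We make an analogous argument for a budget of $k$ cut edges. Given fractional edge lengths, we contract less than a $1/k$ fraction of the total length (Section 2). Averaged over suitable length functions, a $k$-edge cut crosses less than one contracted piece. So for some length function it crosses none (Section 4).

The main work is to show that this small contraction suffices (Section 3). After it, balls of radius $r$ away from well-separated hubs have at most $Kr$ vertices, where $K=\operatorname{poly}(k,\log m)$. A standard hierarchical decomposition would still pay at each of $\Theta(\log m)$ scales. We instead track the running maximum of the density $|B(x,r)|/r$ as $r$ grows:

- Where the density is far below its running maximum, the decomposition can avoid cutting at $x$.
- Where the density is near a maximum that has not recently doubled, cutting at $x$ is almost free, using portals.
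- The maximum doubles only $O(\log K)$ times at the relevant scales.

We use several standard tools: the Vitali covering argument, region growing by local growth ratios [FRT, Ba], portals [Ar, Ta], and Räcke's passage from distances to cuts [Rä, AF]. Apart from dynamic programming on tree decompositions, the only result used without proof for Theorem 1 is the algorithm of [CLPPS].

**Conventions.** Parallel edges are listed explicitly, and loops created by contraction are deleted. In a multigraph, $d$ is the unit-length shortest-path distance and $B(x,r)$ is the set of vertices within distance $r$ of $x$. Diameters of vertex sets are measured in $d$. Constants are not optimized.

## 2. Contracting a few edges

Fix an integer $K\ge2$. A connected multigraph is *$K$-tame* if for each integer $j\ge0$ it comes with a possibly empty set $R_j$ of *hubs* such that:

- **(T1)** distinct vertices of $R_j$ are at distance greater than $2^{j+6}$;
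- **(T2)** if $|B(x,2^j)|>K2^j$, then $d(x,R_j)\le 2^{j+1}$.

**Lemma 4.** Given a connected multigraph $\Gamma$ on $N$ vertices, one can find in polynomial time a set $F$ of at most $64N\lceil\log N\rceil/K$ edges, and hub sets that make $\Gamma/F$ $K$-tame.

*Proof.* Start with all $R_j$ empty. Apply the following operations to the current graph, for any $j$, as long as one is possible.

(a) If $x$ violates (T2) for $j$, add $x$ to $R_j$. Give a *$j$-mark* to every original vertex whose current image lies in $B(x,2^j)$.

(b) If two vertices of $R_j$ violate (T1), contract a shortest path between them. Replace every hub set by its image.

Contraction does not increase distances, so the image of a $j$-marked vertex always lies within distance $2^j$ of $R_j$. In (a), the whole ball $B(x,2^j)$ is at distance greater than $2^j$ from the old $R_j$. Thus more than $K2^j$ vertices receive their first $j$-mark. Hence (a) occurs at most $N/(K2^j)$ times for index $j$, and never for $j\ge\lceil\log N\rceil$.

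Operation (b) for index $j$ decreases $|R_j|$, so it also occurs at most $N/(K2^j)$ times. Each occurrence contracts at most $2^{j+6}$ edges. Summing over $j$ gives the bound. ∎

## 3. Embedding tame graphs

**Proposition 5.** Let $\Gamma=(V,E)$ be a $K$-tame multigraph on $N$ vertices. In polynomial time one can construct

- a multigraph $H$ with $V\subseteq V(H)$ and a tree decomposition of width $O(\log 2N)$,
- a map $\varphi:V(H)\to V$ that is the identity on $V$, and
- pairwise edge-disjoint walks $Q_e$ in $H$, one joining the ends of each $e\in E$,

such that
$$\sum_{uv\in E(H)}d(\varphi(u),\varphi(v))=O(|E|\log K).$$

The rest of this section proves the proposition. The case $N=1$ is trivial, so let $N\ge 2$. Put
$$h=\lceil\log N\rceil,\qquad g=\lceil\log 2h\rceil\ge1,\qquad C=512 .$$
For $i\ge0$, define the density and its running maximum by
$$\theta_i(x)=\frac{|B(x,2^i)|}{2^i},\qquad \sigma_i(x)=\max_{0\le j\le i}\theta_j(x)\ \ge 1 .$$
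Since balls are nested,
$$\theta_j(x)\le2^{i-j}\theta_i(x)\qquad(j\le i).\tag{1}$$
Let
$$D_i=\{x:\ \sigma_i(x)>C\theta_i(x)\},$$
and let $D_i=\emptyset$ for $i<0$. By (1), $D_i\neq\emptyset$ implies $2^i>C$.

### 3.1 The sets $D_i$ can be avoided

**Lemma 6.** Let $r=2^i$, and let $f:V\to\mathbb Z$ change by at most 1 along every edge. Let $P$ be a path from $z$ to $z'$ inside $B(z,r/4)$. Then $P$ has at least $|f(z')-f(z)|-10r/C$ edges along which $f$ changes and which have no end in $D_i$.

*Proof.* Let $Z=D_i\cap B(z,r/4)$ and $U=B(z,r/2)$. For $x\in Z$ we have $U\subseteq B(x,r)$, so $\theta_i(x)\ge|U|/r$. By the definition of $D_i$ and (1), there is a power of two $r_x$ with $1\le r_x<r/C$ and
$$|B(x,r_x)|>Cr_x|U|/r .$$
This ball lies in $U$.

Scan these balls in order of non-increasing radius, and keep each one that is disjoint from those already kept. The kept balls are disjoint subsets of $U$, so their radii sum to at most $r/C$. Every $x\in Z$ is within distance $2r_y$ of the center $y$ of a kept ball. Therefore
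$$|f(Z)|\le\sum_{y\text{ kept}}(4r_y+1)\le5r/C .$$

For each pair of consecutive integers between $f(z)$ and $f(z')$, some edge of $P$ has these two values at its ends. At most $10r/C$ such pairs meet $f(Z)$. The other pairs give the required edges. ∎

Call an edge *$i$-active* if it has no end in $D_i\cup D_{i-g}$. Let $d_i$ be the shortest-path pseudometric in which $i$-active edges have length 1 and all other edges have length 0.

**Lemma 7.** With $r=2^i$, we have $d_i\le d\le 8d_i+r/4$.

*Proof.* The first inequality is clear. For the second, we use the following observation.

Let $d^*$ be the pseudometric of some nonnegative edge lengths, and let $\rho$ be a positive integer. Suppose that, for every $z$, each path inside $B(z,\rho)$ from $z$ to a vertex $z'$ with $d(z,z')=\rho$ has length at least $\rho/\kappa$. Then $d\le\kappa d^*+\rho$. To see this, follow a $d^*$-shortest path and start a new segment whenever it first reaches $d$-distance $\rho$ from the start of the current segment. If there are $t$ complete segments, then $d^*\ge t\rho/\kappa$ and $d\le(t+1)\rho$.

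Let $d'$ be the pseudometric in which edges meeting $D_{i-g}$ have length 0 and the others have length 1. We claim that
$$d\le2d'+r/8.\tag{2}$$
This is trivial if $D_{i-g}=\emptyset$. Otherwise put $s=2^{i-g}\le r/2$, and apply Lemma 6 at level $i-g$ with $f=d(z,\cdot)$. Since $s/4-10s/C\ge s/8$, the observation applies with $\rho=s/4$ and $\kappa=2$. This gives (2).

If $D_i=\emptyset$, then $d_i=d'$ and we are done. Otherwise apply Lemma 6 at level $i$ with $f=d'(z,\cdot)$. If $d(z,z')=r/4$, then (2) gives $f(z')\ge r/16$. An edge along which $f$ changes has no end in $D_{i-g}$. So every path from $z$ to $z'$ inside $B(z,r/4)$ has at least $r/16-10r/C\ge r/32$ edges that are $i$-active. Apply the observation with $\rho=r/4$ and $\kappa=8$. ∎

### 3.2 A partition at one scale

Call $x$ *$i$-light* if $\theta_{i+6}(x)\le K$. Call it *$i$-exposed* if it is $i$-light and $x\notin D_i\cup D_{i-g}$. Put
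$$q_i(x)=\frac{|B(x,2^{i+6})|}{|B(x,2^i)|},\qquad \chi_i(x)=1+2\ln(1+q_i(x)).$$
Fix one end $x_e$ of every edge $e$.

**Lemma 8.** Given $0\le i<h$ and edge weights $w\ge0$, one can compute in polynomial time a partition of $V$ into sets of diameter at most $2^{i+12}$, such that the edges between different sets have total weight at most
$$2^{-i}\sum_{e:\ x_e\text{ is }i\text{-exposed}}w(e)\,\chi_i(x_e).$$

*Proof.* Write $r=2^i$ and $q=q_i$, and omit the prefix "$i$-".

*Phase 1: hubs.* Let $R=R_{i+6}$. By (T2), every vertex $x$ that is not light has $d_i(x,R)\le d(x,R)\le128r$. If $R=\emptyset$, all vertices are light and we skip this phase.

For the $r$ integers $t\in(128r,129r]$, let $V_t=\{x:d_i(x,R)\le t\}$. An edge leaving $V_t$ has its ends at $d_i$-distances $t$ and $t+1$ from $R$. Hence it is active, both its ends are light, and it determines $t$. We can therefore choose $t$ such that the edges leaving $V_t$ have weight at most
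$$\frac1r\sum_{e:\ x_e\text{ exposed}}w(e).$$

The set $V_t$ is the union of the $d_i$-balls of radius $t$ around the hubs. By Lemma 7, each of these lies within $d$-distance $1033r$ of its hub. By (T1), hubs are more than $4096r$ apart. So these balls are disjoint and no edge joins two of them. Make each ball a part.

*Phase 2: the rest.* Let $W$ be the set of unassigned vertices, all of which are light. While $W\ne\emptyset$, choose a *center* $v\in W$ minimizing $q(v)$, and let $W_t=\{u\in W:d_i(v,u)\le t\}$.

Let $A_t$ be the weight of the active edges with both ends in $W_t$. Let $\gamma_t$ be the weight of the edges between $W_t$ and $W\setminus W_t$. The latter edges are active and have both ends in $W_{t+1}$, so $A_{t+1}\ge A_t+\gamma_t$.

Put $\mu=A_{3r}/q(v)$. If $\mu>0$, then
$$\sum_{t=2r}^{3r-1}\frac{\gamma_t}{A_t+\gamma_t+\mu}\le\sum_{t=2r}^{3r-1}\ln\frac{A_{t+1}+\mu}{A_t+\mu}\le\ln(1+q(v)).$$
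The index $t$ of the smallest term on the left thus satisfies
$$\gamma_t\le\frac{\ln(1+q(v))}{r}\Big(A_t+\gamma_t+\frac{A_{3r}}{q(v)}\Big).\tag{3}$$
If $\mu=0$, then $\gamma_{2r}=0$ and (3) holds with $t=2r$. Make $W_t$ a part and remove it from $W$. By Lemma 7, $W_{3r}\subseteq B(v,25r)$, so the part has diameter at most $50r$.

Now sum (3) over all centers. Each edge $e$ counted on the right is active and has both ends in the current $W$. Hence $x_e$ is exposed and $q(v)\le q(x_e)$.

An edge is counted in $A_t+\gamma_t$ at most once, since one of its ends is then removed.

If $e$ is counted in $A_{3r}$ for the center $v$, then $d(v,x_e)\le25r$, and so
$$B(v,r)\subseteq B(x_e,26r)\subseteq B(v,64r).$$
Distinct centers satisfy $d\ge d_i>2r$, so their balls $B(v,r)$ are disjoint. Summing over the centers for which $e$ is counted in $A_{3r}$ gives
$$\sum_v\frac1{q(v)}\le\sum_v\frac{|B(v,r)|}{|B(x_e,26r)|}\le1 .$$
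Thus $e$ contributes at most $2w(e)\ln(1+q(x_e))/r$ in Phase 2. Adding Phase 1 proves the lemma. ∎

### 3.3 Summing over scales

Let $j(x,i)$ be the least integer $j$, if one exists, such that
$$\max(0,i-g)\le j\le i\qquad\text{and}\qquad\theta_j(x)\ge\frac{\sigma_{i+15}(x)}{2C}.\tag{4}$$
Put $\omega_i(x)=2^{j(x,i)}$ if $j(x,i)$ exists, and $\omega_i(x)=2^i$ otherwise. In Section 3.4, cutting an edge $e$ at level $i$ will cost $O(\omega_i(x_e))$.

**Lemma 9.** For a vertex $x$, let $I$ be the set of $i\in\{0,\dots,h-1\}$ for which $x$ is $i$-exposed. Then
$$\sum_{i\in I}2^{-i}\omega_i(x)\chi_i(x)=O(\log K).$$

*Proof.* Omit $x$ from the notation. Assume $I\neq\emptyset$, and let $i^*=\max I$ and $\Lambda=\log(64CK)$.

Since $x$ is $i^*$-light, (1) gives $\theta_t\le64K$ for $i^*\le t\le i^*+6$. Since $x\notin D_{i^*}$, we have $\sigma_{i^*}\le C\theta_{i^*}$. Hence $\log\sigma_{i^*+6}\le\Lambda$.

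For $i\in I$ we have $q_i=64\,\theta_{i+6}/\theta_i\le64C\,\sigma_{i+6}/\sigma_i$, and so
$$\chi_i=O\big(1+\log(\sigma_{i+6}/\sigma_i)\big).$$
By telescoping, $\sum_{i=0}^{i^*}\log(\sigma_{i+6}/\sigma_i)\le6\Lambda$. As $2^{-i}\omega_i\le1$, it remains to prove that $\sum_{i\in I}2^{-i}\omega_i=O(\Lambda)$.

Call $j$ a *record* if $j=0$ or $\lfloor\log\sigma_j\rfloor>\lfloor\log\sigma_{j-1}\rfloor$. At a record, $\theta_j=\sigma_j$. There are at most $\Lambda+1$ records up to $i^*$.

First consider those $i\in I$ for which $(i,i+15]$ contains a record. The first record after such an $i$ is either at most $i^*$ or the first record after $i^*$. So there are at most $15(\Lambda+2)$ such indices, and each contributes at most 1.

For any other $i\in I$, let $j$ be the last record with $j\le i$. Then $\sigma_{i+15}<2\sigma_j=2\theta_j$. If $j\ge i-g$, then $j$ satisfies (4). If $j<i-g$, then $x\notin D_{i-g}$ gives
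$$\theta_{i-g}\ge\frac{\sigma_{i-g}}{C}\ge\frac{\sigma_j}{C}>\frac{\sigma_{i+15}}{2C},$$
so $i-g$ satisfies (4). In both cases $2^{-i}\omega_i\le2^{j-i}+2^{-g}$.

The terms $2^{j-i}$ sum to at most 2 for each record $j$, and $h2^{-g}\le1$. So these indices contribute at most $2(\Lambda+1)+1$. ∎

### 3.4 Proof of Proposition 5

**Clusters.** For $0\le i<h$, let $\mathcal P_i$ be the partition given by Lemma 8 for the weights $w(e)=\omega_i(x_e)$. Let $\mathcal P_h=\{V\}$. The *level-$l$ clusters* are the parts of the common refinement of $\mathcal P_l,\dots,\mathcal P_h$. They have diameter at most $2^{l+12}$. Let $X_l(x)$ be the level-$l$ cluster containing $x$.

Regard clusters of different levels as distinct objects. They form a rooted tree. Attach each $x\in V$ as a leaf below $X_0(x)$, and call the resulting tree $\mathcal T$. Every node of $\mathcal T$ is a vertex of $H$. For a cluster $X$, let $\varphi(X)$ be any element of $X$.

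**Portal locations.** For each $0\le j<h$, scan the balls $B(x,2^j)$ in order of non-increasing cardinality, and keep each one that is disjoint from those already kept. For every $x$, we can then fix a center $p_j(x)$ of a kept ball with
$$d(x,p_j(x))\le2^{j+1},\qquad|B(p_j(x),2^j)|\ge|B(x,2^j)|.\tag{5}$$

**Walks.** Let $e=xy$ with $x=x_e$. If no $\mathcal P_i$ separates $x$ and $y$, let $Q_e$ be the walk $x,X_0(x),y$. Otherwise let $i$ be the largest index for which $\mathcal P_i$ separates them, and let $X=X_{i+1}(x)=X_{i+1}(y)$.

- If $j(x,i)$ does not exist, let $Q_e$ follow the $x$–$y$ path in $\mathcal T$.
- If $j=j(x,i)$ exists, let $Q_e$ be
$$x,\ X_0(x),\dots,X_j(x),\ (j,p_j(x),X),\ X_j(y),\dots,X_0(y),\ y .$$

A triple $(j,p,X)$ used here is a further vertex of $H$, called a *portal*, with $\varphi(j,p,X)=p$. Walks that name the same triple share this vertex. The edge set of $H$ consists of one separate edge for each step of each walk, so the walks are edge-disjoint.

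**Total length.** Give an edge $uv$ of $H$ the length $d(\varphi(u),\varphi(v))$. A step between a level-$l$ cluster and its child has length $O(2^l)$. By (5), a step at a portal $(j,p,X)$ has length $O(2^j)$. Thus $Q_e$ has length $O(1)$ if $e$ is never separated, and $O(\omega_i(x_e))$ otherwise.

By Lemmas 8 and 9, the total length is at most a constant times
$$|E|+\sum_{i<h}\ \sum_{e\text{ separated by }\mathcal P_i}\omega_i(x_e)\ \le\ |E|+\sum_{e}\ \sum_{\substack{i<h\\ x_e\ i\text{-exposed}}}2^{-i}\omega_i(x_e)\chi_i(x_e)\ =\ O(|E|\log K).$$

**Tree decomposition.** We use the tree $\mathcal T$. The bag of a node contains that node and its parent, if any. In addition, whenever $Q_{xy}$ uses a portal $(j,p,X)$, add this portal to every bag on the path of $\mathcal T$ from $X_j(x)$ to $X_j(y)$. All paths for one portal contain $X$, so its bags form a subtree. The ends of each edge of $H$ share a bag. Hence this is a tree decomposition.

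It remains to count the portals in the bag of a level-$l$ cluster $Y$. Such a portal comes from an edge $e$ with an end in $Y$. The parameters $i,j$ of this edge satisfy
$$i-g\le j\le l\le i+1 .$$
Fix $i$ and $j$. Then $X$ is determined, as the level-$(i+1)$ cluster containing $Y$. So we only need to count the possible locations $p=p_j(x)$, where $x=x_e$.

Fix $y_0\in Y$ and let $U=B(y_0,2^{l+13})$. Since $d(x,y_0)\le2^{l+12}+1$, (5) gives
$$B(p,2^j)\subseteq U\subseteq B(x,2^{l+14}).$$
By (5), (4) and $l+14\le i+15$,
$$|B(p,2^j)|\ge2^j\theta_j(x)\ge\frac{2^j\,\theta_{l+14}(x)}{2C}\ge2^{j-l-24}|U| .$$
The balls $B(p,2^j)$ for distinct $p$ are disjoint subsets of $U$. So there are at most $2^{l-j+24}$ choices of $p$. The number of portals in the bag is therefore at most
$$\sum_{i\ge l-1}\ \sum_{j\ge i-g}2^{l-j+24}=2^{g+27}=O(h).$$
All steps take polynomial time. ∎

## 4. From distances to small cuts

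We now prove Theorem 3. Put
$$\eta=\lceil\log4m\rceil,\qquad T=c_1k^2\eta,\qquad K=T\eta,$$
where the integer constant $c_1$ is chosen below.

**Lemma 10.** There is an absolute constant $c_0$, independent of $c_1$, with the following property. Given positive rationals $(y_e)_{e\in E(G)}$ of sum 1, one can compute in polynomial time a host $(H,\psi)$, a tree decomposition of $H$ of width $O(\log 2m)$, and prices $\pi:E(G)\to\{0,\dots,T\}$ such that:

1. $\sum_ey_e\pi(e)\le\beta$, where $\beta=c_0\log K$;
2. for every labeling $\zeta$ of $G$ with $\pi(\delta_G(\zeta))<T$, there is a labeling $\xi$ of $H$ with $\xi\circ\psi=\zeta$ and $|\delta_H(\xi)|\le\pi(\delta_G(\zeta))$.

*Proof.* Subdivide each edge $e$ into a path of $\lceil my_e\rceil$ edges, called its *pieces*. The resulting multigraph $\Gamma$ has $L\le2m$ edges.

Apply Lemma 4 to each component of $\Gamma$, and let $F$ be the set of all contracted pieces. A component with $L'\ge1$ edges has at most $2L'\le 4m$ vertices. Hence
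$$|F|\le128L\eta/K=128L/T .$$
Apply Proposition 5 to each component of $\Gamma/F$, and take the disjoint union of the results to obtain $H$ and $\varphi$. Let $\psi$ send each vertex of $G$ to its image in $V(\Gamma/F)\subseteq V(H)$.

*This is a host.* Let $\xi$ be a labeling of $H$. If $\xi\circ\psi$ cuts an edge $e$, then some piece $f$ of $e$ is an edge of $\Gamma/F$ whose ends get different labels under $\xi$. So $\xi$ cuts an edge of $Q_f$. These walks are edge-disjoint, so $|\delta_G(\xi\circ\psi)|\le|\delta_H(\xi)|$.

*Prices.* For each edge $uv$ of $H$, fix a shortest path in $\Gamma/F$ from $\varphi(u)$ to $\varphi(v)$. The *load* of a piece is the number of these paths that use it. Give each piece in $F$ the price $T$, and each other piece the price $\min(T,\text{load})$. By Proposition 5, the total price of all pieces is at most
$$T|F|+O(L\log K)=O(m\log K).$$
Let $\pi(e)$ be the least price of a piece of $e$. Since $e$ has at least $my_e$ pieces, item 1 follows.

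*Item 2.* For each $e\in\delta_G(\zeta)$, choose a piece of price $\pi(e)$. Extend $\zeta$ to a labeling of $\Gamma$ that cuts exactly the chosen pieces. Each chosen piece has price less than $T$. It is therefore not in $F$, and its price equals its load.

So the extended labeling descends to a labeling $\zeta'$ of $\Gamma/F$. Put $\xi=\zeta'\circ\varphi$. Then $\xi\circ\psi=\zeta$. If $\xi$ cuts an edge of $H$, the path fixed for that edge contains a chosen piece. Hence $|\delta_H(\xi)|$ is at most the total load of the chosen pieces, which is $\pi(\delta_G(\zeta))$. ∎

**Proof of Theorem 3.** We use multiplicative weights. Start with $u_e=1$ for all $e$, and run $\tau=T\eta$ rounds. In round $t$, apply Lemma 10 to $y_e=u_e/\sum_fu_f$. Add the host to the list, call its prices $\pi_t$, and multiply each $u_e$ by $1+\pi_t(e)/T$. All numbers have polynomial bit length.

Each round multiplies $\sum_eu_e$ by at most $1+\beta/T$. Since $2^z\le1+z$ for $z\in[0,1]$, at the end we have
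$$2^{\sum_t\pi_t(e)/T}\le u_e\le m\exp(\beta\tau/T)\qquad\text{for every }e .$$
Taking logarithms gives
$$\frac1\tau\sum_t\pi_t(e)\le\frac{\log m}{\eta}+2\beta\le\alpha,\qquad\text{where }\alpha=1+2c_0\log(c_1k^2\eta^2).$$
Choose the absolute constant $c_1$ so large that $\alpha<c_1k\eta$ for all $k,\eta\ge1$. Then $\alpha k<T$ and $\alpha=O(\log2k+\log\log4m)$.

Let $|\delta_G(\zeta)|\le k$. By averaging, some round $t$ satisfies
$$\pi_t(\delta_G(\zeta))\le\alpha|\delta_G(\zeta)|<T .$$
Item 2 of Lemma 10 gives the required labeling of that round's host. ∎

## 5. The algorithm

**Proof of Theorem 1.** Feasibility is a unary subset-sum problem, so assume that a feasible set exists. Solving that problem also settles graphs without edges.

*Step 1: unit costs, with an extra $\log\log$ term.* Let $G$ be a multigraph with $m\ge1$ unit-cost edges, and let $k^*$ be the optimum. Compute the lists of Theorem 3 for $k=1,\dots,m$.

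In each host $(H,\psi)$, give the vertex $u$ the weight $a(\psi^{-1}(u))$. Among the $0/1$-labelings $\xi$ whose label-1 vertices have total weight $b$, find one minimizing $|\delta_H(\xi)|$, if there is one. This is the standard dynamic program on a tree decomposition, whose states are a labeling of a bag and an accumulated weight. It runs in polynomial time because the width is $O(\log2m)$ and the weights are unary.

Each resulting $\xi\circ\psi$ describes a feasible set with at most $|\delta_H(\xi)|$ cut edges. By Theorem 3 with $k=\max(1,k^*)$, the best of these sets has cut size
$$O\big(\log(2+k^*)+\log\log4m\big)\cdot k^*.\tag{6}$$

*Step 2: very small optima.* By [CLPPS], one can decide deterministically in time $2^{O(k^3)}n^{O(1)}$ whether a simple $n$-vertex graph has a bisection cutting at most $k$ edges. The algorithms of [AKW, Ku] would serve equally well. For $0\le k\le m$, our decision problem reduces to this one as follows.

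Let $M=a(V(G))$. Add isolated vertices $z_1,z_2$ of weights $2M-b$ and $M+b$. Every partition into two sides of equal weight separates $z_1$ from $z_2$. The possible sides of $z_1$ are exactly the sets $S\cup\{z_1\}$ with $S$ feasible.

Next replace each vertex $v$ by a clique on $(m+2)a(v)$ vertices. Replace the edges of $G$ by distinct edges between the corresponding cliques. A cut with at most $k$ edges splits no clique. So the resulting simple graph has a bisection cutting at most $k$ edges if and only if $k^*\le k$.

To find a solution, merge the vertices of $G$ one at a time into $z_1$ or $z_2$, adding their weights. Repeat the clique replacement and the test each time, and keep a choice for which the answer remains yes.

This finds an optimal solution in polynomial time if $k^*\le(\log4m)^{1/3}$. Otherwise $\log\log4m<3\log k^*$, and (6) is $O(k^*\log(2+k^*))$. This proves the theorem for unit-cost multigraphs.

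*Step 3: arbitrary costs.* Try every $w\in\{0\}\cup\{c(e):e\in E(G)\}$ and every $\kappa\in\{1,\dots,|E(G)|\}$. Contract all edges of cost greater than $w$, adding vertex weights. Replace each remaining edge $e$ by $\lceil\kappa c(e)/w\rceil\le\kappa$ parallel unit edges. When $w=0$, no edges remain. Run the unit-cost algorithm on each of these instances that is feasible, and return the resulting set of least original cost.

Let $S$ be any feasible set. If $\delta(S)=\emptyset$, the choice $w=0$ gives a solution of cost zero. Otherwise consider $\kappa=|\delta(S)|$ and $w=\max_{e\in\delta(S)}c(e)$. No edge of $\delta(S)$ is contracted. In the unit-cost instance, $S$ cuts $k'$ edges, where
$$k'\le\kappa^2\qquad\text{and}\qquad k'\le\frac{\kappa\,c(\delta(S))}{w}+\kappa\le\frac{2\kappa\,c(\delta(S))}{w}.$$
The original cost of any cut in this instance is at most $w/\kappa$ times its number of unit edges. So the returned set costs at most
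$$\frac w\kappa\cdot O(\log(2+k'))\,k'=O(\log(2+\kappa))\cdot c(\delta(S)).\qquad∎$$

**Proof of Corollary 2.**

*Item 1.* Apply Theorem 1 with $a\equiv1$ and $b=1,\dots,s$, and return the sparsest set found.

*Item 2.* By trying all sizes, it suffices to treat sets of size exactly $s$. Merge parallel edges, adding their costs.

Without terminals, use $a\equiv1$ and $b=s$. To require $u\in S$ and $v\notin S$, use $b=n+s$, $a(u)=n+1$, $a(v)=b+1$, and weight 1 elsewhere. If $\mathrm{OPT}=0$, Theorem 1 finds an optimum.

Otherwise, one of the values $\Delta=2^jc(e)$, with $e\in E$ and $0\le j\le\lceil\log|E|\rceil$, satisfies $\mathrm{OPT}\le\Delta\le2\,\mathrm{OPT}$. We try them all. Call an edge *cheap* if it costs at most $\Delta/s^2$. Delete the cheap edges and add a vertex $z$ of weight $b+1$. Join $z$ to every vertex that had cheap edges, at a cost equal to the total cost of those edges.

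The feasible sets do not change. The cut cost of a feasible set increases by twice the cost of the cheap edges inside it. This increase lies in $[0,\Delta]$. The old optimal set now costs at most $3\,\mathrm{OPT}$, and it cuts at most $s^2$ old edges and $s$ new ones. Theorem 1 therefore returns a set of cost $O(\log(1+s))\,\mathrm{OPT}$.

*Item 3.* Karger's sampling theorem [Ka] states the following. Keep the edges of a multigraph independently, with probabilities such that every cut has expected size at least a sufficiently large constant times $\log n$. Then with high probability every cut has between $1/2$ and $3/2$ times its expected size.

Let $\nu$ be a sufficiently large constant times $(\log n)/\lambda$. Round each $\nu c(e)$ independently to an adjacent integer, preserving its expectation, and delete edges of cost zero. With high probability every cut now costs between $\nu/2$ and $3\nu/2$ times its original cost. The new costs are integers, so the original optimal bisection now cuts $O((\mathrm{OPT}/\lambda)\log n)$ edges. Apply Theorem 1. ∎
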